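\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\coker{\operatorname{coker}}
\def\corank{\operatorname{corank}}
\def\Aut{\operatorname{Aut}}
\def\re{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\newtheorem{claim}{Claim}

\title{Random Minors of Hadamard Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a random $k\times k$ submatrix of any $N\times N$ complex Hadamard matrix is invertible with probability tending to $1$, provided that $k\to\infty$ and $k=o(N)$. This applies to the Fourier matrix of every finite abelian group, where it gives an uncertainty principle for random sets with no oversampling at all. For the Walsh matrix we also show that, in the same range, the cokernel of the submatrix follows the Cohen--Lenstra distribution at every finite set of odd primes.
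\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Main Theorems}

This paper concerns the vanishing of minors of Hadamard matrices. By a \textbf{Hadamard matrix} we mean an $N\times N$ complex matrix $A$ whose entries have modulus $1$ and which satisfies $A^*A=NI$. Real Hadamard matrices are examples, and so is the character table of any finite abelian group.

Let $M=M(A,k)$ be the submatrix of $A$ on a uniformly random set of $k$ rows and an independent uniformly random set of $k$ columns.

\begin{thm}\label{thm:main}
Consider any sequence of Hadamard matrices $A$ and integers $k$ with $k\to\infty$ and $k/N\to0$. Then $M(A,k)$ is invertible with probability tending to $1$.
\end{thm}

\noindent The condition $k\to\infty$ is needed, since about half of the $2\times2$ minors of a real Hadamard matrix vanish. An upper bound on the entries would also not be enough: for the direct sum of two Hadamard matrices, $M$ is singular unless the same number of rows and of columns falls in the first summand.

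Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:uniform}
For every $\epsilon>0$ there is a constant $C$ such that, if $C\le k\le N/C$, then at most an $\epsilon$ fraction of the $k\times k$ minors of any $N\times N$ Hadamard matrix vanish.
\end{cor}

\begin{cor}\label{cor:basis}
Suppose that $\min(k,N-k)$ tends to infinity and is $o(N)$. Then with probability tending to $1$, a random set of $k$ columns of $A$ and an independent random set of $N-k$ standard basis vectors together form a basis of $\C^N$.
\end{cor}

Our method does not reach the middle range, such as $k=N/2$, and it gives no lower bound on the least singular value of $M$.

We can say more about the \textbf{Walsh matrix}, which has $N=2^n$ and entries $A_{xy}=(-1)^{x\cdot y}$ for $x,y\in\F_2^n$. For a finite set $P$ of primes, write $\Z_P=\prod_{p\in P}\Z_p$.

\begin{thm}\label{thm:walsh}
Let $A$ be the Walsh matrix, with $k\to\infty$ and $k/N\to0$. Let $P$ be a finite set of odd primes, and $B$ a finite abelian group whose order has all its prime factors in $P$. Then
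\[\P\big(\coker(M)\otimes\Z_P\cong B\big)\longrightarrow\frac{1}{|\Aut(B)|}\prod_{p\in P}\prod_{i\ge1}(1-p^{-i}).\]
\end{thm}

\noindent The prime $2$ must be excluded, because $M$ has rank $1$ modulo $2$.

\subsection{Connection to Uncertainty Principles and Random Cokernels}

The submatrix on rows $X$ and columns $Y$ has a kernel exactly when some nonzero vector $f$ supported on $Y$ has $Af$ supported outside $X$. Statements excluding such vectors are discrete uncertainty principles, and go back to Donoho and Stark \cite{ds}. For the Fourier matrix of prime order no minor vanishes, by Chebotarev's theorem (see \cite{tao}). In composite order, subgroups produce vanishing minors, so one asks what happens for random sets.

This is the problem of the linear independence of random ``spikes and sines'', studied in \cite{crt,cr,tropp}. Those results come from estimates on singular values, and need substantially more rows than columns. For a general Hadamard matrix, Rudelson's inequality \cite{rud} shows that $O(k\log k)$ random rows suffice for $k$ columns. Farrell \cite{far} found the limiting singular value distribution of proportional submatrices of the Fourier matrix, but such a limit cannot detect a single zero singular value. Theorem~\ref{thm:main} shows that for $k$ random columns exactly $k$ rows suffice, which is the least possible number. To our knowledge the square case was open, even for the Fourier and Walsh matrices.

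For matrices with independent random signs, invertibility is a theorem of Koml\'os \cite{kom}. The limit in Theorem~\ref{thm:walsh} was obtained for Haar random matrices by Friedman and Washington \cite{fw}, and for general independent entries by Wood \cite{wood}. Wood \cite[Open Problem 3.10]{icm} asked which ensembles with dependent entries have the same limit; see \cite{raj} for recent work allowing dependence inside each column. Theorem~\ref{thm:walsh} gives an ensemble of this kind with very little randomness: when $k\approx\sqrt N$, all $k^2$ entries are determined by $O(k\log k)$ bits.

The paper is arranged as follows. Section~\ref{sec:background} collects the standard facts we use. In Section~\ref{sec:candidates} we state Theorems~\ref{thm:zeros} and~\ref{thm:equi}, which describe every vector that could lie in the kernel of $M$, and deduce the main theorems from them. Section~\ref{sec:smallball} proves a small ball estimate for sums of random columns, with a failure probability small enough for a union bound. Theorems~\ref{thm:zeros} and~\ref{thm:equi} are proved in Sections~\ref{sec:zeros} and~\ref{sec:equi}, and the corollaries in Section~\ref{sec:cors}.

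\section{Orthogonality, Random Subsets, and Cokernels}\label{sec:background}

\subsection{Orthogonality}
We use $x$ for rows and $y$ for columns, and write $\E_x$ for the average over all $N$ rows. For $f\in\C^N$ and any function $g$ on the rows,
\begin{equation}\label{eq:orth}
\begin{gathered}
\E_x|Af(x)|^2=\|f\|_2^2,\qquad f(y)=\E_x\,\overline{A_{xy}}\,Af(x),\\
\sum_y\big|\E_x\,\overline{g(x)}A_{xy}\big|^2=\E_x|g(x)|^2.
\end{gathered}
\end{equation}
The transpose of a Hadamard matrix is again a Hadamard matrix. We write $f_1^*\ge f_2^*\ge\cdots$ for the moduli of the entries of $f$ in decreasing order, and $e(t)=\exp(2\pi i t)$.

\subsection{Random Subsets}
Until Section~\ref{sec:cors} we assume that $k\to\infty$ and $k/N\to0$. An event holds \textbf{with high probability} if its probability tends to $1$.

Let $x_1,x_2,\dots$ and $y_1,y_2,\dots$ be independent uniform orderings of the rows and of the columns. Put $X_j=\{x_1,\dots,x_j\}$ and $Y_j=\{y_1,\dots,y_j\}$, and let $M_j=A[X_j,Y_j]$, so that $M=M_k$. A given set of $a$ columns lies in $Y_k$ with probability at most $(k/N)^a$.

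Hoeffding's inequality \cite{hoef} says that an average of $m$ independent variables in $[-1,1]$ exceeds its mean by $t$ with probability at most $e^{-mt^2/2}$. We also need the following standard estimate.

\begin{lemma}\label{lemma:sym}
Let $\mathcal G$ be a bounded set of real functions on the rows. Let $x_1',\dots,x_m'$ be independent uniform rows, and $\epsilon_1,\dots,\epsilon_m$ independent uniform signs. Then
\[\E\sup_{g\in\mathcal G}\Big(\E_x|g(x)|-\frac1m\sum_{x\in X_m}|g(x)|\Big)\le\frac2m\,\E\sup_{g\in\mathcal G}\sum_{i=1}^m\epsilon_ig(x_i').\]
\end{lemma}

\begin{proof}
The supremum on the left is a convex function of the empirical measure, so its expectation does not decrease if we sample with replacement \cite[Theorem 4]{hoef}. Now apply symmetrization, and remove the absolute values by the contraction principle \cite[Chapter 11]{blm}.
\end{proof}

\subsection{Cokernels}
Let $P$ and $B$ be as in Theorem~\ref{thm:walsh}. Let $m=\prod_{p\in P}p^{\ell}$, where $\ell$ is so large that $\prod_{p\in P}p^{\ell-1}$ annihilates $B$. By the Smith normal form, a square integer matrix $Q$ satisfies $\coker(Q)\otimes\Z_P\cong B$ if and only if its kernel modulo $m$ is isomorphic to $B$.

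\begin{thm}[Friedman and Washington \cite{fw}]\label{thm:fw}
As $t\to\infty$, the probability that a uniform $t\times t$ matrix over $\Z/m\Z$ has kernel isomorphic to $B$ tends to the limit in Theorem~\ref{thm:walsh}.
\end{thm}

\section{Candidates for the Kernel}\label{sec:candidates}

In this section we reduce both main theorems to statements about the vectors annihilated by the first quarter of the rows of $M$. Put $k_0=\lfloor k/4\rfloor$.

\begin{defn}
A \textbf{candidate} is a nonzero vector $f$ supported on $Y_k$ such that $Af$ vanishes on $X_{k_0}$. A \textbf{transposed candidate} is a nonzero vector $f$ supported on $X_k$ such that $A^Tf$ vanishes on $Y_{k_0}$. We use these terms over $\C$ and, for the Walsh matrix, over $\Z/m\Z$.
\end{defn}

\begin{thm}\label{thm:zeros}
Fix $\beta>0$. With high probability, for every candidate $f$ over $\C$, the function $Af$ vanishes on at most $\beta N$ rows.
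\end{thm}

\begin{thm}\label{thm:equi}
Let $A$ be the Walsh matrix, and fix $\beta>0$ and an odd $m>1$. With high probability, every candidate $f$ over $\Z/m\Z$ satisfies $|\E_x\,e(Af(x)/m)|\le\beta$.
\end{thm}

\noindent By symmetry, the same statements hold for transposed candidates.

To use these theorems we grow the matrix by one row and one column at a time, as Costello, Tao and Vu did for symmetric matrices \cite{ctv}. Over a field, call the orderings \textbf{$(d,\beta)$-good} if the following holds, along with its transposed version: for every $d$-dimensional space whose nonzero elements $f$ are candidates, the functions $Af$ have at most $\beta N$ common zeros.

\begin{lemma}\label{lemma:drift}
If $N\ge2k$, the probability that the orderings are $(d,\beta)$-good and $\corank(M_k)\ge d$ is at most $7\beta^{1/3}$.
\end{lemma}

\begin{proof}
We may assume $\beta\le1/256$. Put $c_j=\corank(M_j)$, so that $c_{j+1}\le c_j+1$. For $k_0\le j<k$, step $j$ consists of revealing $y_{j+1}$ and then $x_{j+1}$.

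The row $x_{j+1}$ raises the rank unless it is a common zero of the functions $Af$ with $f\in\ker A[X_j,Y_{j+1}]$. Say that this row \emph{fails} if there are at most $\beta N$ such common zeros and $x_{j+1}$ is one of them. Define failure of $y_{j+1}$ in the same way, using the left kernel of $M_j$. Say that a step fails if its row or its column does. Given the past, each step fails with probability at most $4\beta$.

Suppose the orderings are good and step $j$ does not fail. If $c_j\ge d$, the new column raises the rank. The kernel of $A[X_j,Y_{j+1}]$ then has dimension $c_j$, so the new row raises the rank too. If $c_j=d-1$, then either the column raises the rank, or this kernel has dimension $d$ and the row raises it. In every case,
\[c_{j+1}\le\max(c_j-1,\,d-1).\]

Now suppose also that $c_k\ge d$. If $c_j<d$ for some $j\in[k_0,k)$, take the last such $j$. Step $j$ fails, and every later step that does not fail lowers the corank. So at least half of the last $k-j$ steps fail. If there is no such $j$, let $F$ be the number of failures among all $t=k-k_0\ge3c_{k_0}$ steps. Then $0<c_k\le t/3+F-(t-F)$, so $F>t/3$. In both cases, for some $t\ge1$ at least a third of the last $t$ steps fail. This has probability at most $\sum_{t\ge1}2^t(4\beta)^{t/3}\le7\beta^{1/3}$.
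\end{proof}

\begin{prop}
Theorem~\ref{thm:zeros} implies Theorem~\ref{thm:main}, and Theorem~\ref{thm:equi} implies Theorem~\ref{thm:walsh}.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:zeros}, for each fixed $\beta$ the orderings are $(1,\beta)$-good over $\C$ with high probability. Lemma~\ref{lemma:drift} bounds the probability that $M$ is singular by $7\beta^{1/3}+o(1)$. This proves the first assertion.

For the second we show that the last few rows act like uniform ones, in the manner of \cite{maples,nw}. Take $m$ as in Theorem~\ref{thm:fw}, fix $\epsilon>0$, and choose $d$ with $7(2\cdot3^{-d})^{1/3}\le\epsilon$.

Let $p\in P$. For a $d$-dimensional space $K$ over $\F_p$, the proportion of common zeros of the functions $Af$ is $p^{-d}\sum_{f\in K}\E_x\,e(Af(x)/p)$. By Theorem~\ref{thm:equi}, the orderings are therefore $(d,2\cdot3^{-d})$-good over $\F_p$ with high probability. For any fixed $t$, we apply this and Lemma~\ref{lemma:drift} with $k-t$ in place of $k$. It follows that $M_{k-t}$ has corank less than $d$ modulo $p$ with probability at least $1-\epsilon-o(1)$.

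Next reveal the last $t$ columns. Every nonzero vector $f$ in the left kernel of $M_{k-t}$ modulo $p$ is a transposed candidate. So with high probability each such $A^Tf$ has at most $2N/5$ zeros. In that case each new column shrinks the left kernel with probability at least $1/2$, as long as it is nonzero. Hence if $t$ is large in terms of $\epsilon$, then with probability at least $1-2\epsilon|P|-o(1)$ the matrix $A[X_{k-t},Y_k]$ has independent rows modulo every $p\in P$. Its kernel $K$ modulo $m$ is then free of rank $t$.

Finally reveal the last $t$ rows. Each row $x$ defines an element $f\mapsto Af(x)$ of $\operatorname{Hom}(K,\Z/m\Z)$. For uniform $x$, the nontrivial Fourier coefficients of its distribution are $\E_x\,e(Af(x)/m)$ with $f\in K\setminus\{0\}$. With high probability these are all $o(1)$, by Theorem~\ref{thm:equi}. Excluding the rows already used changes the distribution by $O(k/N)$. Since $m$ and $t$ are fixed, the last $t$ rows define a $t\times t$ matrix on $K$ which is within $o(1)$ of uniform in total variation. Its kernel is the kernel of $M$ modulo $m$. We finish by applying Theorem~\ref{thm:fw}, letting $t\to\infty$ and then $\epsilon\to0$.
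\end{proof}

\section{Sums of Random Columns}\label{sec:smallball}

We now show that a combination of $b$ random columns with comparable coefficients is small on only a few rows. What matters is that the exceptional probability is superexponentially small in $b$ when $b=o(N)$.

The proof adds the columns one at a time, as in Lindeberg's method, and tracks a barrier function of the kind used for controlled martingales \cite{az}. A column that would raise the barrier too much is set aside. As in the Kleitman--Winston argument \cite{kw}, such a column must come from a short list determined by its predecessors.

\begin{lemma}\label{lemma:smallball}
For every $0<\eta<1$ there are $\theta,b_0>0$ such that the following holds whenever $b_0\le b\le N/b_0$. Let $g$ be a function on the rows, and let $c_1,\dots,c_b\in\C$ satisfy $\frac12\le\sqrt b\,|c_j|\le2$. Let $z_1,\dots,z_b$ be distinct random columns, each of which takes any given value with probability at most $2/N$, conditionally on the previous ones. Then with probability at least $1-(b/N)^{\theta b}$, the function
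\[F(x)=g(x)+\sum_{j=1}^bc_jA_{xz_j}\]
satisfies $|F(x)|\le\eta$ for at most $56\eta N$ rows $x$.
\end{lemma}

\begin{proof}
For $\eta^2\le s\le5$ and $w\in\C=\mathbb R^2$, let
\[\psi(s,w)=s^{-1/2}\exp\big(-|w|^2/2s\big).\]
For any unit vector $v$ in the plane,
\[\partial_v^2\psi=\Big(\frac{\langle w,v\rangle^2}{s^2}-\frac1s\Big)\psi\le\Big(\frac{|w|^2}{s^2}-\frac1s\Big)\psi=2\,\partial_s\psi.\]
The derivatives of $\psi$ of order at most three are bounded on this domain. So there is $C=C(\eta)$ such that $|\nabla\psi|\le C$, where the gradient is taken in $w$, and by Taylor's theorem
\begin{equation}\label{eq:taylor}
\psi(s-|h|^2,w+h)\le\psi(s,w)+\langle\nabla\psi(s,w),h\rangle+C|h|^3
\end{equation}
whenever $|h|\le1$ and both sides are defined.

Start from $S_0=g$ and $s_0=\eta^2+\sum_j|c_j|^2\in[\frac14,5]$. Given $S_{j-1}$ and $s_{j-1}$, regard $\nabla\psi$ as a complex number and put
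\[\gamma_j(y)=\E_x\,\overline{\nabla\psi(s_{j-1},S_{j-1}(x))}\,A_{xy}.\]
If $|\gamma_j(z_j)|>b^{-1/2}$, we \emph{skip} $j$, and set $S_j=S_{j-1}$ and $s_j=s_{j-1}$. Otherwise we set $S_j(x)=S_{j-1}(x)+c_jA_{xz_j}$ and $s_j=s_{j-1}-|c_j|^2$.

Let $\Psi_j=\E_x\psi(s_j,S_j(x))$, so that $\Psi_0\le2$. Since $|A_{xz_j}|=1$ for every $x$, inequality \eqref{eq:taylor} gives $\Psi_j\le\Psi_{j-1}+2/b+8Cb^{-3/2}$. Hence $\Psi_b\le5$ for large $b$, whatever the columns are.

By \eqref{eq:orth} we have $\sum_y|\gamma_j(y)|^2\le C^2$, so at most $C^2b$ columns cause $j$ to be skipped. Put $\rho=\eta^3/4$. The probability of more than $\rho b$ skips is at most $2^b(2C^2b/N)^{\rho b}$. If $b_0$ is large, this is at most $(b/N)^{\theta b}$ with $\theta=\rho/2$.

Suppose there are at most $\rho b$ skips. The sum of $|c_j|^2$ over the skipped indices is then at most $\eta^3$. Thus $\eta^2\le s_b\le2\eta^2$ and, since distinct columns are orthogonal, $\E_x|F-S_b|^2\le\eta^3$. So $|F-S_b|>\eta$ on at most $\eta N$ rows. Also $\psi(s_b,w)\ge1/(11\eta)$ when $|w|\le2\eta$, so $|S_b|\le2\eta$ on at most $55\eta N$ rows. Every row with $|F|\le\eta$ is of one of these two kinds.
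\end{proof}

\section{Proof of Theorem~\ref{thm:zeros}}\label{sec:zeros}

We sort the candidates by how many large entries they have. The \textbf{scale} of a candidate $f$ is the least $a\le k$ maximizing $a^{3/4}f_a^*$. Multiplying $f$ by a constant, we may assume throughout that
\begin{equation}\label{eq:scale}
f_a^*=a^{-1/2},\qquad f_j^*\le a^{1/4}j^{-3/4}\quad\text{for all }j.
\end{equation}
Lemma~\ref{lemma:smallball} will handle the large scales, and we will show that the small scales do not occur. Fix $\epsilon>0$. It is enough to prove the theorem with probability $1-\epsilon-o(1)$.

\begin{claim}\label{claim:l1}
There is $C_1=C_1(\epsilon)$ such that, with probability at least $1-\epsilon$, for all $a$ every candidate of scale $a$ satisfies $\E_x|Af(x)|\le C_1(a/k)^{1/4}$.
\end{claim}

\begin{proof}
Condition on $Y_k$. Let $\mathcal B$ be the set of vectors $h$ supported on $Y_k$ with $h_j^*\le j^{-3/4}$ for all $j$, and let
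\[Z=\sup_{h\in\mathcal B}\Big(\E_x|\re Ah(x)|-\frac1{k_0}\sum_{x\in X_{k_0}}|\re Ah(x)|\Big)\ge0.\]
For $y\in Y_k$ put $\xi(y)=\sum_{i\le k_0}\epsilon_iA_{x_i'y}$. Lemma~\ref{lemma:sym} gives $\E Z\le\frac2{k_0}\sum_{j\le k}j^{-3/4}\,\E\xi_j^*$.

By Khintchine's inequality, $\E|\xi(y)|^8=O(k^4)$. Since $j(\xi_j^*)^8\le\sum_y|\xi(y)|^8$, we get $\E\xi_j^*=O(k^{1/2}(k/j)^{1/8})$. Summing over $j$ gives $\E Z=O(k^{-1/4})$.

If $f$ is a candidate of scale $a$, then $a^{-1/4}f$ and $ia^{-1/4}f$ lie in $\mathcal B$, and $Af$ vanishes on $X_{k_0}$. Hence $\E_x|Af|\le2a^{1/4}Z$, and the claim follows from Markov's inequality.
\end{proof}

From now on we consider only candidates satisfying the bound in Claim~\ref{claim:l1}. By \eqref{eq:orth},
\begin{equation}\label{eq:l1}
a^{-1/2}\le\max_y|f(y)|\le\E_x|Af(x)|\le C_1(a/k)^{1/4}.
\end{equation}
In particular $a\ge k^{1/4}$ once $k$ is large.

Choose $0<\eta<1$ with $57\eta\le\beta$, and take $\theta$ from Lemma~\ref{lemma:smallball}. Choose an integer $L\ge15$ with $2/L+2/\sqrt L\le\eta^3$, and put $\gamma=\theta/(48L^2)$.

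\vspace{12pt}
\noindent{\bf The case $k/a\le(N/a)^\gamma$.}
\vspace{12pt}

Obtain $\tilde f$ from $f$ by rounding the real and imaginary part of each entry towards zero, to a multiple of $1/(L\sqrt a)$. Treating the $La$ largest entries separately and using \eqref{eq:scale},
\[\|f-\tilde f\|_2^2\le La\cdot\frac{2}{L^2a}+\sum_{j>La}a^{1/2}j^{-3/2}\le\frac2L+\frac2{\sqrt L}\le\eta^3.\]

Let $b=\lceil a/2\rceil$. The $b$ numbers $f_j^*$ with $a/2<j\le a$ lie between $a^{-1/2}$ and $2^{3/4}a^{-1/2}$. So at least $b$ entries of $\tilde f$ have modulus between $1/(2\sqrt b)$ and $2/\sqrt b$.

Only the $L^{4/3}a$ largest entries of $f$ can survive the rounding. Hence the real and imaginary parts of $L\sqrt a\,\tilde f(y_j)$, for $j\le k$, form a vector in $\Z^{2k}$ whose $\ell^1$ norm is at most
\[\sqrt2\,La^{3/4}\sum_{j\le L^{4/3}a}j^{-3/4}\le R,\qquad\text{where }R=6L^2a.\]
There are at most $2^R\binom{2k+R}{R}\le(8k/a)^R$ such vectors. For large $N/k$, this is at most $(N/a)^{2\gamma R}=(N/a)^{\theta a/4}$.

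Fix one of the possible sequences $(\tilde f(y_1),\dots,\tilde f(y_k))$ before the columns are chosen. Select $b$ positions whose values are in the range above, and condition on the columns in all other positions. By Lemma~\ref{lemma:smallball}, we have $|A\tilde f|\le\eta$ on at most $56\eta N$ rows, except with probability $(b/N)^{\theta b}\le(a/N)^{\theta a/2}$. Summing over all sequences and scales, the exceptional probability is at most
\[\sum_{a\ge1}(k/N)^{\theta a/4}=o(1).\]

Finally, $|Af-A\tilde f|>\eta$ on at most $\eta N$ rows, by \eqref{eq:orth}. So $Af$ has at most $57\eta N\le\beta N$ zeros.

\vspace{12pt}
\noindent{\bf The case $k/a>(N/a)^\gamma$.}
\vspace{12pt}

We show that with high probability there is no such candidate. We use Maurey's sampling argument, which plays a similar role in \cite{rv}, to place half of the $a$ largest entries of $f$ inside one of a few small sets.

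Put $\sigma=C_1(a/N)^{\gamma/4}$. By \eqref{eq:l1}, we have $\E_x|Af|\le\sigma$ and $a\sigma^2\ge1$. By the inversion formula in \eqref{eq:orth}, $f$ lies in the convex hull of the $4N$ vectors $y\mapsto2\sigma\zeta\overline{A_{xy}}$, where $x$ is a row and $\zeta\in\{\pm1,\pm i\}$. Let $f'$ be the average of
\[q=\lceil512\,a\sigma^2\log(N/a)\rceil\]
independent samples from a distribution on these vectors with mean $f$. Applying Hoeffding's inequality to real and imaginary parts, for each column $y$ we get
\[\P\Big(|f'(y)-f(y)|>\frac1{4\sqrt a}\Big)\le4\exp\Big(-\frac{q}{256\,a\sigma^2}\Big)\le\frac a{2N}.\]
Fix an outcome in which this happens for at most $a/2$ columns, and let
\[S=\{y:|f'(y)|\ge1/(2\sqrt a)\}.\]
By \eqref{eq:scale}, we have $|S\cap Y_k|\ge a/2$ and $|S|\le4^{4/3}a+a/2\le7a$.

The set $S$ is determined by $a$ and a multiset of $q$ of our $4N$ vectors. It therefore belongs to a family that does not depend on $Y_k$. For large $N/k$ we have $q\le a(a/N)^{\gamma/3}$, so this family has at most $(5eN/q)^q\le e^a$ members. A fixed set of at most $7a$ columns meets $Y_k$ in $a/2$ or more elements with probability at most $2^{7a}(k/N)^{a/2}$. So the probability that this case occurs is at most
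\[\sum_{a\ge1}\big(2^7e\sqrt{k/N}\big)^a=o(1).\]
This proves Theorem~\ref{thm:zeros}, and with it Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:equi}}\label{sec:equi}

In this section $A$ is the Walsh matrix and $V=\F_2^n$. Modulo $m$ we can no longer neglect a few skipped columns, so we use the group structure instead. We first show that candidates have large support, and then that vectors with large support have equidistributed transforms.

Both steps use the hashing behind sparse Walsh transform algorithms (see \cite{shv}). Let $u_1,\dots,u_d,w_1,\dots,w_r$ be a basis of $V$, let $U$ be the span of the $u_i$, and put $D=2^d$. The \textbf{bucket} of $y$ is $\pi(y)=(u_i\cdot y)_i\in\F_2^d$. The \textbf{bucket sums} of $f$ at $x$ are
\[f_b(x)=\sum_{\pi(y)=b}f(y)(-1)^{x\cdot y}.\]
We have $Af(x+\sum_it_iu_i)=\sum_b(-1)^{t\cdot b}f_b(x)$. Since $m$ is odd, this is an invertible linear map from the bucket sums at $x$ to the values of $Af$ on $x+U$. For a uniformly random basis, two distinct columns share a bucket with probability at most $1/D$.

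\subsection{Excluding sparse candidates}

Fix an odd prime $p$, and put $\kappa(\epsilon)=4\epsilon\log_2(ep/4\epsilon)$. The next lemma is a finite field relative of the list-decoding bound of Haviv and Regev \cite{hr}.

\begin{lemma}\label{lemma:count}
Let $1\le a\le N/8$ and $0<\epsilon\le1/4$, and let $g:V\to\F_p$. There are at most $2^{20a}(N/a)^{24\kappa(\epsilon)a}$ vectors $f\in\F_p^V$ with at most $a$ nonzero entries such that $Af$ differs from $g$ on at most $\epsilon N$ rows.
\end{lemma}

\begin{proof}
Let $\Lambda(a)$ be the maximum of this number over $g$, with $\Lambda(0)=1$. Choose $D\in[4a,8a)$, a random basis, and a uniform $x_0\in V$. The cosets $x_0+U$ and $x_0+w_i+U$ contain $T=(r+1)D\le8a\log_2(N/a)$ points in all, each uniformly distributed.

Fix one of the vectors $f$ being counted. By Markov's inequality, with probability at least $1/4$ both of the following hold: at most $a/2$ points of its support share a bucket with another such point, and $Af$ differs from $g$ at no more than $4\epsilon T$ of the $T$ points. Fix a basis and an $x_0$ for which this holds for at least a quarter of the vectors.

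For each such vector, record the values of $Af$ at the $T$ points, and the set of buckets containing exactly one point of the support. There are at most $2^{\kappa(\epsilon)T}2^D$ records. A record determines the bucket sums at $x_0$ and at each $x_0+w_i$. If $y$ is the only point of the support in bucket $b$, then $f_b(x_0)\ne0$ and $f_b(x_0+w_i)=(-1)^{w_i\cdot y}f_b(x_0)$. As $p$ is odd, this determines $y$, and then $f(y)$.

So the record determines a vector $f'$ such that $f-f'$ has at most $a/2$ nonzero entries. Its transform differs from $g-Af'$ on at most $\epsilon N$ rows. Therefore
\[\Lambda(a)\le2^{10a}(N/a)^{8\kappa(\epsilon)a}\Lambda(\lfloor a/2\rfloor).\]
We iterate this, using $\sum_{j\ge0}2^{-j}a\log_2(2^jN/a)\le3a\log_2(N/a)$.
\end{proof}

\begin{prop}\label{prop:sparse}
There is $\delta=\delta(m)>0$ such that, with high probability, every candidate over $\Z/m\Z$ has at least $\delta k$ nonzero entries.
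\end{prop}

\begin{proof}
Some multiple of a candidate has prime order, so it is enough to work over $\F_p$ for each $p$ dividing $m$. For $a\le\delta k$, put $\epsilon_a=(2a/k_0)\log(epk/a)$. We bound the expected number of candidates with exactly $a$ nonzero entries.

Those for which $Af$ is nonzero on more than $\epsilon_aN$ rows contribute at most
\[\binom Nap^a\Big(\frac kN\Big)^ae^{-\epsilon_ak_0}\le\Big(\frac{a}{epk}\Big)^a.\]
For the others, note that $\kappa(\epsilon_a)\log(k/a)\to0$ as $a/k\to0$. We can therefore choose $\delta$ so that $\epsilon_a\le\frac14$, $24\kappa(\epsilon_a)\le\frac12$ and $(k/a)^{24\kappa(\epsilon_a)}\le2$. By Lemma~\ref{lemma:count} with $g=0$, they contribute at most
\[2^{20a}(N/a)^{24\kappa(\epsilon_a)a}(k/N)^a\le\big(2^{21}\sqrt{k/N}\big)^a.\]
Both bounds sum to $o(1)$ over $1\le a\le\delta k$.
\end{proof}

\subsection{Equidistribution for large supports}

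A candidate of additive order $m'$ can be regarded as a candidate over $\Z/m'\Z$, with the same exponential sum. Treating each divisor of $m$ separately, we may consider only candidates of order exactly $m$. Then $sf$ is a candidate for every nonzero $s\in\Z/m\Z$. By Proposition~\ref{prop:sparse} and a union bound over at most $m^k$ coefficient sequences, Theorem~\ref{thm:equi} follows from the next statement.

\begin{prop}
Fix $\beta,\delta>0$. Let $c\in(\Z/m\Z)^k$ be such that $sc$ has at least $\delta k$ nonzero entries for every $s\ne0$, and put $F(x)=\sum_{j\le k}c_j(-1)^{x\cdot y_j}$. Then, uniformly in $c$,
\[\P\big(|\E_x\,e(F(x)/m)|>\beta\big)=o(m^{-k}).\]
\end{prop}

\begin{proof}
For $\zeta\in\{\pm1,\pm i\}$, put $\varphi(v)=\re(\zeta e(v/m))$. Let $\mathcal A$ be the event that the average of $\varphi(F(x))$ over $x\ne0$ is at least $\beta/2$. For large $N$, the event in the proposition implies $\mathcal A$ for one of the four values of $\zeta$. So it is enough to bound $\P(\mathcal A)$.

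Choose $\theta>0$ with $\theta(1+\log m)\le\beta^2/64$, and then $\ell$ with $m\cos(\pi/m)^\ell\le\theta$. Choose $\eta>0$ with $\eta\le\delta/(2\ell)$ and $4m\eta/(\delta\theta)\le\beta/8$. Take $D\in(\eta k/2,\eta k]$, and note that $r=\log_2(N/D)\to\infty$. Choose a uniformly random basis, independently of the columns.

Call a bucket \emph{full} if, for each $s\ne0$, it contains at least $\ell$ of the $y_j$ with $sc_j\ne0$. Let $\mathcal E$ be the event that at most $\theta D$ buckets are not full, and that the average of $\varphi(F)$ over the $rD$ points of the cosets $w_i+U$ is at least $\beta/4$.

\begin{claim}
We have $\P(\mathcal E)\ge\frac\beta8\P(\mathcal A)$.
\end{claim}

Indeed, fix columns for which $\mathcal A$ holds. Each of the $rD$ points is uniform in $V\setminus\{0\}$ and $\varphi\le1$, so the condition on the average holds with probability at least $\beta/4$. Now let $S$ be a set of at least $\delta k$ columns, and let $n_b$ be the number of them in bucket $b$. The bound on collisions gives $\E\sum_b(n_b-|S|/D)^2\le|S|$. Since $|S|/2D\ge\ell$, the expected number of buckets with $n_b<\ell$ is at most $4D^2/|S|\le4\eta D/\delta$. Summing over $s$ and using Markov's inequality, more than $\theta D$ buckets fail to be full with probability at most $\beta/8$. This proves the claim.

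To bound $\P(\mathcal E)$ we fix the basis instead. At the cost of a factor $2^k$ we may take the $y_j$ to be independent and uniform, since they are then distinct with probability at least $2^{-k}$. Condition on their buckets, and suppose at most $\theta D$ buckets are not full. The signs $(-1)^{w_i\cdot y_j}$ remain independent and uniform, so the $rD$ bucket sums at $w_1,\dots,w_r$ are independent. By Fourier inversion, the sum for a full bucket $b$ takes any given value with probability at most
\[\frac1m\sum_{s\in\Z/m\Z}\ \prod_{\pi(y_j)=b}\big|\cos(2\pi sc_j/m)\big|\le\frac{1+\theta}m.\]
Here we used that $|\cos(2\pi t/m)|\le\cos(\pi/m)$ for $t\not\equiv0$, because $m$ is odd.

Thus the joint law of the bucket sums is at most $((1+\theta)m^\theta)^{rD}\le e^{\beta^2rD/64}$ times the uniform law. The same is then true of the values of $F$ on the cosets $w_i+U$. Under the uniform law, the average of $\varphi$ reaches $\beta/4$ with probability at most $e^{-\beta^2rD/32}$, by Hoeffding's inequality. Altogether,
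\[\P(\mathcal A)\le\frac8\beta\,2^k\exp\big(-\beta^2\eta rk/128\big).\]
This is $o(m^{-k})$, since $r\to\infty$.
\end{proof}

\section{Proofs of the Corollaries}\label{sec:cors}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Suppose that for some $\epsilon$ no constant $C$ works. Choosing a counterexample for each $C=1,2,\dots$ gives a sequence with $k\to\infty$ and $k/N\to0$, along which $M$ is singular with probability greater than $\epsilon$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Let $Y$ be the set of chosen columns, and $X$ the set of the $k$ indices whose standard basis vectors were not chosen. The chosen vectors form a basis exactly when $A[X,Y]$ is invertible. If $k\le N/2$, we apply Theorem~\ref{thm:main}.

Suppose instead that $k>N/2$. If $f\ne0$ is supported on $Y$ and $Af$ vanishes on $X$, then $g=Af$ is a nonzero vector supported on $X^c$, and $A^*g=Nf$ vanishes on $Y^c$. So if $A[X,Y]$ is singular, then so is $A[X^c,Y^c]$. We now apply Theorem~\ref{thm:main} with $N-k$ in place of $k$.
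\end{proof}

\end{document}
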